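\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rg}{rg}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}

\title{Algebraic Hopf Invariants and Homotopies of Linear Thickness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a nullhomotopic $L$-Lipschitz map from a finite complex $X$ to a simply-connected finite complex $Y$ can be contracted through $C(L+1)$-Lipschitz maps, where $C$ depends only on $X$ and $Y$. For nullhomotopies this settles a question going back to Gromov. The best general bound in the literature is quadratic, and the linear bound was known for targets with positive weights.

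The result holds in every component of the mapping space and for families with any number of parameters. Thus in each component and each degree, the finite bars in the persistent homology of the logarithm of the Lipschitz constant have bounded length. The proof uses algebraic Hopf invariants with values in the Quillen model to construct an approximate scaling of a gauge orbit. We then show that approximate Maurer-Cartan elements can be corrected at the cost of a constant factor.
\end{abstract}

\tableofcontents

\section{Introduction}

Once two maps $f,g:X\rightarrow Y$ are known to be homotopic, the next question is: ``How complicated do the maps in between have to be?'' For simply-connected spaces, Wierstra's algebraic Hopf invariants \cite{Wie}, which extend those of Sinha and Walter \cite{SW}, decide whether $f$ and $g$ are rationally homotopic. They attach a Maurer-Cartan element to each map, and homotopy classes become gauge orbits. In this paper we study the shape of such an orbit at infinity and use it to answer the quantitative question.

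We measure a map by its Lipschitz constant. The \emph{thickness} of a homotopy is the supremum of the Lipschitz constants of its intermediate maps. Gromov \cite{Gro99} conjectured that homotopic $L$-Lipschitz maps to a simply-connected finite complex are joined by a homotopy whose thickness is polynomial in $L$, and he remarked that he knew no example in which a linear bound fails. Linear bounds for special targets were found in \cite{FW}, \cite{CDMW} and \cite{CMW}. Manin \cite{Man} proved the polynomial bound. For nullhomotopies he obtained thickness $O(L^2)$ in general, and $O(L)$ if $Y$ has positive weights, i.e.\ if its minimal model has a contracting one-parameter group of automorphisms. He left open whether linear thickness can be achieved for other targets, such as the rigid spaces of Arkowitz and Lupton \cite{AL}. We show that it always can.

\begin{theorem}\label{thmnull}
Let $X$ and $Y$ be finite simplicial complexes, or compact Riemannian manifolds, with $Y$ simply-connected. There is a constant $C=C(X,Y)$ such that every nullhomotopic $L$-Lipschitz map $X\rightarrow Y$ is nullhomotopic through $C(L+1)$-Lipschitz maps.
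\end{theorem}

This is a special case of a theorem about mapping spaces. For a path component $\M$ of $Map(X,Y)$, let $\M_L\subseteq \M$ be the subspace of $L$-Lipschitz maps. Our main result is the following.

\begin{theorem}\label{thmmain}
Let $X$ and $Y$ be as above, let $\M$ be any path component of $Map(X,Y)$ and let $m\geq 1$. There is a constant $C=C(X,Y,\M,m)$ such that, for all $L\geq 1$, every continuous map
$$(D^m,\partial D^m)\rightarrow(\M,\M_L)$$
is homotopic relative to $\partial D^m$ to a map into $\M_{CL}$.
\end{theorem}

\begin{corollary}\label{corbars}
For every $\M$ and $j$ there is a constant $C$ such that, for all $L\geq1$, a class in $H_j(\M_L)$ which vanishes in $H_j(\M)$ already vanishes in $H_j(\M_{CL})$. In other words, the finite bars in the degree $j$ persistent homology of $(\M,\log_+\mathrm{Lip})$ have bounded length.
\end{corollary}

Block, Manin and Weinberger proved such a bound for the component of the constant maps when $Y$ has positive weights (Theorem 7.3 of \cite{BMW}). They also found pairs of homotopic $L$-Lipschitz maps, in components that vary with $L$, which require thickness of order $L^{4/3}$. The dependence of $C$ on $\M$ in Theorem \ref{thmmain} can therefore not be removed. We make no claim about the Lipschitz constant in the time direction, for which a linear bound is false in general \cite{CDMW}.

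To describe the proof, let $(\fl,\partial)$ be the minimal Quillen model of $Y$. A Lipschitz map $f$ determines a Maurer-Cartan element $f^*\omega\in\Omega^*(X)\otimes\fl$. The graded Lie algebra $\fl$ is free, so it has scaling automorphisms $\delta_t$, but in general they do not commute with $\partial$. Consequently $\delta_tf^*\omega$ solves the Maurer-Cartan equation only modulo brackets of length at least three. The following theorem shows that such an error is harmless. We write $A_k$ for the part of $A$ of bracket length $k$ and $\|\cdot\|$ for the supremum norm.

\begin{theorem}\label{thmapprox}
Let $X\subset\R^N$ be a cubical complex whose cubes have side $T=2^i$, and let $f:X\rightarrow Y$ be a Lipschitz map such that $f^*\omega$ is gauge equivalent to $A$. Let $\varepsilon>0$ and suppose that there is a degree one element $B\in\Omega^*(X)\otimes\fl$ with the following properties.
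\begin{enumerate}
\item Both $B$ and its curvature have norm at most $K$, and the curvature vanishes in lengths one and two.
\item We have $\|A_k-B_k\|\leq KT^{k-1-\varepsilon}$ for all $k$.
\end{enumerate}
Then $f$ is homotopic to a $C$-Lipschitz map, where $C$ depends only on $Y$, $N$, $K$ and $\varepsilon$.
\end{theorem}

The equations in lengths one and two involve only the cohomology ring of $Y$. The rest of the homotopy type enters through the second condition. To verify that condition along a homotopy, we use algebraic Hopf invariants to reduce the gauge orbit to a finite-dimensional semialgebraic object. We then show that this object is invariant under $\delta_t$ up to a polynomially small error.

We use two earlier results from quantitative topology, namely Manin's shadowing principle \cite{Man} and the theorem of Berdnikov and Manin \cite{BM} on linear nullhomotopies in wedges of spheres. The idea of contracting a map by algebraic scaling also comes from \cite{Man}. Inserting a thin layer at each of many scales is an idea from the construction of efficient self-maps by Berdnikov, Guth and Manin \cite{BGM}. The relation between bracket length and Lipschitz bounds goes back to Gromov \cite{Gro78}; see also \cite{Ell}.

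\section{Conventions}

\begin{convention}
All vector spaces and differential forms are real, and we use the Koszul sign rule. Mapping spaces consist of unbased continuous maps and carry the compact-open topology.
\end{convention}

\begin{definition}
Let $T\geq1$ be a power of two. A \emph{complex of mesh $T$} is a finite union of faces of the standard tiling of $\R^N$ by cubes of side $T$. After subdivision it is also a complex of mesh $S$, for every power of two $1\leq S\leq T$. Lipschitz constants are measured in the path metric, that is, cube by cube.
\end{definition}

\begin{convention}\label{convspaces}
A simplicial complex with $N$ vertices is bi-Lipschitz homeomorphic to the set of points of $[0,1]^N$ whose largest coordinate is $1$ and whose support is a simplex. We may therefore take all domains to be cubical. If $Y$ is a Lipschitz retract of $Y'$, then Theorem \ref{thmmain} for $Y'$ implies it for $Y$. We therefore replace the target by a smooth regular neighborhood in a Euclidean space. So $Y$ is a compact simply-connected submanifold of codimension zero, and the family in Theorem \ref{thmmain} may be assumed to take values in its interior.
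\end{convention}

\begin{convention}
The constants in the notation $O(\cdot)$ may depend on $Y$, on the ambient dimension $N$, and on constants called $K$ and $\varepsilon$ in the hypotheses. They never depend on a scale parameter, and they depend on the domain only when we say that it is fixed. The same applies to functions written as $T^{o(1)}$. We fix an integer $n$, depending only on $N$, which exceeds all the dimensions and bracket lengths that occur.
\end{convention}

\part{Preliminaries}

\section{Flat forms and Maurer-Cartan elements}

In this section we introduce the Lie algebra that models maps to $Y$, together with norms that measure its elements at a given scale.

\subsection{Flat forms}

We write $\Omega^*(X)$ for Whitney's algebra of flat forms, the bounded forms with bounded differential (see \cite{Whi} and Section 2 of \cite{BM}). It computes the real cohomology of $X$. Flat forms restrict to subpolyhedra, can be glued along them, and pull back along Lipschitz maps. A $\lambda$-Lipschitz map multiplies the supremum norm $\|\alpha\|$ of a $j$-form by at most $\lambda^j$. The algebra $\Omega^*(X)$ is complete in the \emph{flat norm} $\|\alpha\|+\|d\alpha\|$, which defines its topology.

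\begin{lemma}\label{lemforms}
Flat forms have the following properties.
\begin{enumerate}
\item For a pair $(X,X_0)$ of mesh $T$ there is a linear extension operator $\alpha\mapsto\tilde\alpha$ from $\Omega^*(X_0)$ to $\Omega^*(X)$, with $\|\tilde\alpha\|=O(\|\alpha\|)$ and $\|d\tilde\alpha\|=O(\|d\alpha\|+\|\alpha\|/T)$.
\item Consider the ideal of forms on a cube of side $T$ that vanish at a given vertex, or the ideal of forms on $Z\times[0,T]$ that vanish on $Z\times0\cup Z_0\times[0,T]$. It carries an operator $h$ with $dh+hd=\id$ and $\|h\alpha\|=O(T\|\alpha\|)$.
\item For a fixed pair $(X,X_0)$ there is a contraction $(\iota,\pi,h)$ of $\Omega^*(X,X_0)$ onto its cohomology which is bounded in the flat norm. It satisfies $\id-\iota\pi=dh+hd$, $\pi\iota=\id$, $h\iota=0$, $\pi h=0$ and $h^2=0$. In particular $hdh=h$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), extend over one skeleton at a time, by pulling back along the radial projection of each cube and multiplying by a cutoff function. For (2), integrate along the linear contraction, whose tracks have length $O(T)$. By (1), the exact sequence of a triple is split by bounded maps. So if two of its terms are boundedly homotopy equivalent to finite-dimensional complexes, then so is the third. Now (3) follows from (2) by induction on the dimension and the number of cubes, and the usual modification of $h$ gives the side conditions.
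\end{proof}

\subsection{The Quillen model and the gauge group}

Let $(\fl,\partial)$ be the real minimal Quillen model of $Y$. It is the free graded Lie algebra on $W=s^{-1}\tilde H_*(Y)$, which lies in positive degrees. We have $\partial=\partial_1+\partial_2+\cdots$, where $\partial_r$ raises the bracket length by $r$. An element of degree $i$ and length $k$ has \emph{weight} $i+k$, and for $t\geq0$ we let $\delta_t$ multiply it by $t^{i+k}$. The map $\delta_t$ preserves brackets, and
\begin{equation}\label{eqscaling}
\delta_t\partial=\partial^{(t)}\delta_t,\qquad\text{where }\partial^{(t)}=\partial_1+t\partial_2+t^2\partial_3+\cdots.
\end{equation}

Put $\g(X)=\Omega^*(X)\otimes\fl$, where $\Omega^j(X)\otimes\fl_i$ has degree $j-i$. We write $a_k$ for the length $k$ part of $a\in\g(X)$, and $a_{\geq2}=a-a_1$. The \emph{curvature} of $A\in\g^1(X)$ is
$$\F(A)=dA+\partial A+\tfrac12[A,A],$$
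and $A$ is a Maurer-Cartan element if $\F(A)=0$. Put $d_A=d+\partial+[A,-]$. The Bianchi identity states that $d_A\F(A)=0$.

The Lie algebra $\g^0(X)$ is nilpotent. Its group $G(X)=\exp\g^0(X)$, the gauge group, acts on the Maurer-Cartan elements by
\begin{equation}\label{eqgauge}
e^\xi\cdot A=A-\frac{e^{\ad\xi}-1}{\ad\xi}\,d_A\xi,
\end{equation}
see \cite{GM}. Note that $e^\xi$ fixes $A$ if and only if $d_A\xi=0$. If $\cdot'$ denotes the action defined by a second differential $\partial'$ on $\fl$, then
\begin{equation}\label{eqtwo}
e^\xi\cdot A-e^\xi\cdot'A'=e^{\ad\xi}(A-A')-\frac{e^{\ad\xi}-1}{\ad\xi}\,(\partial-\partial')\xi.
\end{equation}

A Maurer-Cartan element is the same as a morphism from the Chevalley-Eilenberg algebra $C^*(\fl,\partial)$ to $\Omega^*(X)$. We fix a smooth Maurer-Cartan element $\omega\in\g^1(Y)$ for which this morphism is a quasi-isomorphism (see \cite{Chen}, \cite{Hain} and Section 24 of \cite{FHT}).

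\subsection{Norms at a given scale}

Fix a basis of $\fl$ which is homogeneous in degree and length, and let $\|a\|$ be the largest supremum norm of a coefficient of $a\in\g(X)$.

\begin{definition}
For $a\in\g^e(X)$ and $T,\Lambda\geq1$ we put
$$|a|_{T,\Lambda}=\max_k\ \Lambda^{-k}T^{e-k}\|a_k\|\qquad\text{and}\qquad|a|_T=|a|_{T,1}.$$
The \emph{range} of $g=e^\xi\in G(X)$ is $\rg(g)=\max_k\|\xi_k\|^{1/k}$.
\end{definition}

If we shrink $X$ by the factor $T$ and multiply the elements of $\fl$ of weight $w$ and length $k$ by $\Lambda^{-k}T^{-w}$, then $|\cdot|_{T,\Lambda}$ becomes $\|\cdot\|$. The bracket is unchanged, and $\partial$ becomes
\begin{equation}\label{eqnormalized}
\sum_{r\geq1}\Lambda^{-r}T^{1-r}\partial_r.
\end{equation}
Hence the bracket, the differential $\partial$ and the operators $h$ of Lemma \ref{lemforms}(2) are uniformly bounded in these norms. For $A\in\g^1(X)$ the norm $|A|_T$ is nonincreasing in $T$, and $|A|_1=\|A\|$.

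Since the Baker-Campbell-Hausdorff formula respects length, there is a constant $C_{\rg}$, depending only on $\fl$ and $n$, with
\begin{equation}\label{eqrange}
\rg(gg')\leq C_{\rg}\,(\rg(g)+\rg(g')).
\end{equation}
The range does not involve $d\xi$. When we need this derivative, we solve \eqref{eqgauge} for it and obtain
\begin{equation}\label{eqderivative}
|\xi|_T,\ |A|_T,\ |e^\xi\cdot A|_T=O(1)\quad\Longrightarrow\quad|d\xi|_T=O(1).
\end{equation}

\subsection{Comparison and stability}

The results of this subsection also hold when $\partial$ is replaced by zero.

\begin{lemma}\label{lemcompare}
Let $J$ be a differential ideal of forms with an operator $h:J\rightarrow J$ such that $dh+hd=\id$. If $A$ and $A'$ are Maurer-Cartan elements with $A-A'\in J\otimes\fl$, then $A'=e^\xi\cdot A$ for some $\xi\in J\otimes\fl$. If $J$ is as in Lemma \ref{lemforms}(2) and $|A|_T,|A'|_T\leq K$, we can take $|\xi|_T=O(|A-A'|_T)$.
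\end{lemma}

\begin{proof}
Suppose that $A$ and $A'$ agree in lengths less than $k$. Both $\partial$ and the bracket raise the length, so $A_k-A'_k$ is closed. It therefore equals $d\zeta$ for $\zeta=h(A_k-A'_k)$, and $e^\zeta\cdot A$ agrees with $A'$ in lengths at most $k$. We repeat this for $k=1,\dots,n$. Under the additional hypotheses, $|\zeta|_T$, $|d\zeta|_T$ and $|e^\zeta\cdot A-A|_T$ are $O(|A-A'|_T)$ at every step.
\end{proof}

\begin{corollary}\label{corholonomy}
Let $A$ be a Maurer-Cartan element on $X$ with $|A|_T\leq K$. Let $H:Z\times[0,T]\rightarrow X$ be a $K$-Lipschitz homotopy which is constant on $Z_0$. Then $H_T^*A=g\cdot H_0^*A$, where $g$ is trivial on $Z_0$ and $\rg(g)=O(T)$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lemcompare} to $\pr^*H_0^*A$ and $H^*A$, and restrict to $Z\times T$.
\end{proof}

In particular, homotopic Lipschitz maps to $Y$ have gauge equivalent Maurer-Cartan elements.

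\begin{lemma}\label{lemstable}
Let $\sigma$ be a cube of side $T$ and let $B\in\g^1(\sigma)$ satisfy $|B|_T\leq K$ and $|\F(B)|_T\leq K$. Then there is a Maurer-Cartan element $A$ on $\sigma$ with $|A-B|_T=O(|\F(B)|_T)$.
\end{lemma}

\begin{proof}
Put $Q(A)=\partial A+\frac12[A,A]$ and define $A=dhB-hQ(A)$ by recursion on the length. Then
$$B-A=h\F(B)-h(Q(B)-Q(A)),$$
which gives the estimate by induction on the length. Moreover
$$\F(A)=hdQ(A)=hd\F(A)=-h(\partial\F(A)+[A,\F(A)])$$
by the Bianchi identity. A second induction on the length gives $\F(A)=0$.
\end{proof}

\section{The shadowing principle and wedges of spheres}

We now state the two theorems that we take from quantitative topology. Fix a minimal model $m_Y:M_Y\rightarrow\Omega^*(Y)$ and generators $v$ of $M_Y$. The \emph{dilatation} of a morphism $\varphi:M_Y\rightarrow\Omega^*(X)$ is $\max_v\|\varphi(v)\|^{1/\deg v}$. The following is Theorem 4.1 of \cite{Man}; see Section 6 of \cite{BM} for the version with flat forms.

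\begin{theorem}[Shadowing principle]\label{thmshadow}
Let $Y$ be a simply-connected finite complex or compact Riemannian manifold, let $(X,X_0)$ be a simplicial pair with standard simplices and let $L\geq1$. Let $f:X\rightarrow Y$ be a Lipschitz map which is $L$-Lipschitz on $X_0$. Suppose that $f^*m_Y$ is homotopic relative to $X_0$ to a morphism $\varphi$ of dilatation at most $L$. Then $f$ is homotopic relative to $X_0$ to a $CL$-Lipschitz map $f'$. Furthermore, there is a homotopy between $f'^*m_Y$ and $\varphi$ which has dilatation at most $CL$ when realized on $X\times[0,1/L]$. The constant $C$ depends only on $\dim X$, on $Y$ and on the chosen model.
\end{theorem}

\begin{corollary}\label{corshadow}
Let $(X,X_0)$ be a pair of mesh $1$ and let $f:X\rightarrow Y$ be a Lipschitz map which is $K$-Lipschitz on $X_0$. If $\|e^\xi\cdot f^*\omega\|\leq K$ for some $\xi$ vanishing on $X_0$, then $f$ is homotopic relative to $X_0$ to an $O(1)$-Lipschitz map.
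\end{corollary}

\begin{proof}
Triangulate the cubes, and let $m_Y$ be the composite of a minimal model $M_Y\rightarrow C^*(\fl,\partial)$ with $\omega$. The element $e^{t\xi}\cdot f^*\omega$, formed over $\Omega^*(X)\otimes\R[t,dt]$, gives a homotopy relative to $X_0$ from $f^*m_Y$ to a morphism of dilatation $O(1)$.
\end{proof}

A finite wedge of simply-connected spheres is formal, and its cohomology ring is represented by the volume forms of the spheres. The implication (i)$\Rightarrow$(iii) of Theorem A in \cite{BM} therefore gives the following.

\begin{theorem}[Berdnikov-Manin]\label{thmwedge}
Let $Y_0$ be a finite wedge of spheres of dimension at least two and let $X$ be a finite complex. Every nullhomotopic $L$-Lipschitz map $X\rightarrow Y_0$ has a nullhomotopy $X\times[0,1]\rightarrow Y_0$ which is $C(X,Y_0)(L+1)$-Lipschitz.
\end{theorem}

\section{Algebraic Hopf invariants in the Quillen model}\label{sechopf}

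In this section we fix a complex $X$ of mesh $1$, a contraction $(\iota,\pi,h)$ of $\Omega^*(X)$ and a Maurer-Cartan element $A^0\in\g^1(X)$. For $L\geq1$ we write
$$\|a\|_{(L)}=\|\delta_L^{-1}a\|.$$
This is the norm $|a|_L$ computed on the enlarged complex $LX$.

The projection $\pi$ identifies the Maurer-Cartan elements satisfying $hA=0$ with those of the transferred $L_\infty$-structure on $H^*(X)\otimes\fl=Hom(H_*(X),\fl)$. This is Kuranishi's gauge condition, compare \cite{Get}. Putting $f^*\omega$ in this gauge gives a real, unbased version of the algebraic Hopf invariant of \cite{Wie}. We keep the Quillen model rather than its homology because we need the bracket length. The only fact that we use about this construction is the following proposition, which we prove directly.

\begin{proposition}\label{propfactor}
There is a finite-dimensional subspace $E\subseteq\g^0(X)$ such that every $\gamma\in G(X)$ has a factorization
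$$\gamma=g\,e^\xi e^\tau,\qquad\xi\in E,\qquad d_{A^0}\tau=0,$$
which depends continuously on $\gamma$. If $\|\gamma\cdot A^0\|_{(L)}\leq K$, then $\|\log g\|_{(L)}$ and $\|e^\xi\cdot A^0\|_{(L)}$ are $O(1)$.
\end{proposition}

\begin{proof}
Start with $A=\gamma\cdot A^0$. For $k=1,\dots,n$ in turn, replace $A$ by $e^{hA_k}\cdot A$. This leaves the lower lengths unchanged and replaces $A_k$ by $A_k-dhA_k$, which is killed by $h$. We obtain $g$ with $h(g^{-1}\gamma\cdot A^0)=0$. The estimates follow because $h$ commutes with $\delta_L$, the map $\delta_L^{-1}\partial\delta_L=\partial^{(1/L)}$ is uniformly bounded, and $dA$ is controlled by the Maurer-Cartan equation.

Next write $g^{-1}\gamma=e^\xi$. For $k=1,\dots,n$ in turn, multiply $e^\xi$ on the right by $\exp(-d_{A^0}h\xi_k)$, which fixes $A^0$. This replaces $\xi_k$ by $\xi_k-dh\xi_k$ and leaves the lower lengths unchanged. We arrive at a continuous factorization with $h\xi=0$ and $h(e^\xi\cdot A^0)=0$.

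By \eqref{eqgauge}, we have $(e^\xi\cdot A^0)_k=-d\xi_k+P_k$, where $P_k$ is a fixed polynomial in the $\xi_j$ and $d\xi_j$ with $j<k$. Hence
$$\xi_k=\iota\pi\xi_k+hd\xi_k=\iota\pi\xi_k+hP_k.$$
By induction, each $\xi_k$ lies in a finite-dimensional space which does not depend on $\gamma$.
\end{proof}

\part{Homotopies of linear thickness}

\section{Example: Formal targets}

This section explains what has to be proved and is not used later. If $Y$ is formal we can take $\partial=\partial_1$, so that $\delta_t$ commutes with $\partial$. For a nullhomotopic map we have $f^*\omega=\gamma\cdot0$, and $\delta_tf^*\omega=(\delta_t\gamma)\cdot0$ is a path from $0$ to $f^*\omega$ within the gauge orbit, along which no coefficient is larger than in $f^*\omega$. Traversing this path slowly and applying the shadowing principle leads to linear thickness. This is essentially Manin's argument.

Now take $Y=(S^3\vee S^3)\cup e^8$ with $\partial e=[a,[a,b]]$, and let $A$ be a bounded Maurer-Cartan element on an $8$-cube of side $T$. This space has other scalings, but it shows the error made by $\delta_t$. The curvature of $\delta_tA$ is $\pm(1-t)t^8A_e\otimes[a,[a,b]]$, where $A_e$ is the coefficient of $e$, and its integral is $O(T^8)$. On the other hand, $1$-Lipschitz maps from the boundary of the cube to $S^3\vee S^3$ can represent multiples of $[a,[a,b]]$ of order $T^9$. The error is thus of relative size $1/T$, and one may hope to absorb it in a thin layer.

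This has to be done at every scale, without losing a constant factor at each of them. Section \ref{secrefine} gives a construction with a small but unbounded loss. Section \ref{seccollar} removes that loss inside a layer, and Section \ref{seccorrect} assembles the layers.

\section{Refining Maurer-Cartan elements}\label{secrefine}

By \eqref{eqnormalized}, the differential $\partial$ has size $O(1/\Lambda)$ in the norm $|\cdot|_{T,\Lambda}$. For large $\Lambda$ the target therefore behaves like the wedge of spheres $Y_0$ with Quillen model $(\fl,0)$. We begin with this wedge. Its minimal model is $C^*(\fl,0)$. Its Maurer-Cartan element is $\omega_0=\sum\nu_w\otimes w$, where $w$ runs over a basis of $W$ and $\nu_w$ is the normalized volume form of the corresponding sphere. Note that $\omega_0$ has length one.

\begin{lemma}\label{lemfill}
Give $\fl$ the zero differential and let $0<\eta\leq1$. Let $A$ be a Maurer-Cartan element on the unit cube $I^d$ with $\|A\|\leq K$, and suppose that $\|A_{\geq2}\|\leq K\eta$ on $\partial I^d$. Then there is a $\xi$ vanishing on $\partial I^d$ with
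$$\|\xi\|+\|d\xi\|=O(1)\qquad\text{and}\qquad\|(e^\xi\cdot A)_{\geq2}\|=O(\eta^{1/n}).$$
\end{lemma}

\begin{proof}
We may assume $d\geq3$, since otherwise $A_{\geq2}=0$. We first construct a good extension of the boundary values, and then correct its relative homotopy class.

Put $q=\eta^{-1/n}$. The automorphism $\delta_q$ multiplies the $j$-form part of $A_k$ by $q^{j+k-1}$, so $\delta_qA$ has dilatation $O(q)$ on $\partial I^d$. It is gauge equivalent to zero by Lemma \ref{lemcompare}. Apply Theorem \ref{thmshadow} to the constant map. This gives a nullhomotopic $O(q)$-Lipschitz map $f':\partial I^d\rightarrow Y_0$, and a Maurer-Cartan element of dilatation $O(q)$ on $\partial I^d\times[0,1]$ which joins $\delta_qA$ to $f'^*\omega_0$. By Theorem \ref{thmwedge}, a second element of dilatation $O(q)$ joins $f'^*\omega_0$ to zero. Place these on two concentric collars of $\partial I^d$, extend by zero to the remaining cube $Q$, and apply $\delta_q^{-1}$. We obtain a Maurer-Cartan element $A'$ which equals $A$ on $\partial I^d$, vanishes on $Q$, and satisfies $\|A'_k\|=O(q^{1-k})$.

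Choose a basis $\{x_i\}$ of $\fl_{d-1}$ consisting of iterated brackets of the generators $w$. Choose disjoint cubes $Q_i\subset Q$ and $d$-forms $\nu_i$ of integral one supported in $Q_i$. We claim that $A$ is gauge equivalent relative to $\partial I^d$ to
$$A'+\sum_it_i\,\nu_i\otimes x_i,$$
with $t_i=O(1)$ and by a gauge whose logarithm has flat norm $O(1)$. Every element of this form is Maurer-Cartan, since the $\nu_i$ have top degree. If $A$ agrees with one of them in lengths less than $k$, then the difference in length $k$ is closed and vanishes on $\partial I^d$. By Lemma \ref{lemforms}(3) it is the sum of $d\zeta$, with $\zeta$ bounded and vanishing on $\partial I^d$, and a bounded combination of the $\nu_i\otimes x_i$ of length $k$. We apply $e^\zeta$, adjust the $t_i$ and continue. This proves the claim.

Under the isomorphism $\pi_d(Y_0)\otimes\R\cong\fl_{d-1}$, the elements $\pm x_i$ are represented by iterated Whitehead products $f_i^\pm:(Q_i,\partial Q_i)\rightarrow(Y_0,*)$, see Section 13 of \cite{FHT}. Hence there are fixed gauge equivalences, relative to $\partial Q_i$, from $\pm\nu_i\otimes x_i$ to $(f_i^\pm)^*\omega_0$. Let $k_i$ be the length of $x_i$, and apply to these equivalences the endomorphism of $\fl$ that multiplies $W$ by $|t_i|^{1/k_i}$. This gives a bounded gauge on $Q_i$, trivial on $\partial Q_i$, which takes $t_i\nu_i\otimes x_i$ to an element of length one. After applying these gauges, the part of length at least two is $A'_{\geq2}=O(1/q)$.
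\end{proof}

We now return to the differential $\partial$ of $Y$.

\begin{lemma}\label{lemlinear}
There are constants $K_*\geq1$ and $c>0$ with the following property. Let $(X,X_0)$ have mesh $T$, and let $A$ be a Maurer-Cartan element with $|A|_{T,\Lambda}\leq1$ on $X$ and $|A_{\geq2}|_{T,\Lambda}\leq1/\Lambda$ on $X_0$. Then there is a $g\in G(X)$, trivial on $X_0$, with
$$\rg(g)\leq K_*\Lambda T,\qquad|g\cdot A|_{T,\Lambda}\leq K_*,\qquad|(g\cdot A)_{\geq2}|_{T,\Lambda}\leq K_*\Lambda^{-c}.$$
\end{lemma}

\begin{proof}
Put $\eta=1/\Lambda$ and $\eta_d=\eta^{1/n^d}$. Normalize as in \eqref{eqnormalized}, so that the mesh is $1$, the norm is $\|\cdot\|$ and the differential of $\fl$ is $O(\eta)$. By induction on $d$ we apply bounded gauges to arrange that $\|A\|=O(1)$ on $X$ and $\|A_{\geq2}\|=O(\eta_d)$ on $X_0\cup X^{(d)}$. For $d=0$ this is the hypothesis.

Let $\sigma$ be a $d$-cube not contained in $X_0$. With respect to the zero differential on $\fl$, the curvature of $A$ is $O(\eta)$. By Lemma \ref{lemstable} there is a Maurer-Cartan element $A^\sigma$ on $\sigma$ for the zero differential with $\|A-A^\sigma\|=O(\eta)$. On $\partial\sigma$ we have $\|A^\sigma_{\geq2}\|=O(\eta_{d-1})$, so Lemma \ref{lemfill} applies to $A^\sigma$ and gives an element $\xi^\sigma$. By \eqref{eqtwo}, the part of $e^{\xi^\sigma}\cdot A$ of length at least two is $O(\eta_d)$ on $\sigma$. The $\xi^\sigma$ vanish on the boundaries of their cubes, so they glue with the zero element on $X_0$. Extending the result to $X$ by Lemma \ref{lemforms}(1) completes the step. We can take $c=n^{-n}$.
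\end{proof}

\begin{proposition}\label{proprefine}
Let $(X,X_0)$ have mesh $T$, and let $A$ be a Maurer-Cartan element with $|A|_T\leq K$ on $X$ and $\|A\|\leq K$ on $X_0$. Then there is a $g\in G(X)$, trivial on $X_0$, with $\|g\cdot A\|\leq T^{o(1)}$ and $\rg(g)\leq T^{1+o(1)}$.
\end{proposition}

\begin{proof}
Put $b=\lceil\sqrt{\log_2T}\,\rceil$, $T_i=\max(1,2^{-bi}T)$ and $\Lambda_i=K_*^i\max(K,2^{bn/c})$. Initially $|A|_{T_0,\Lambda_0}\leq1$. Suppose that $|A|_{T_i,\Lambda_i}\leq1$. On $X_0$ we have $|A_{\geq2}|_{T_i,\Lambda_i}\leq K\Lambda_i^{-2}\leq1/\Lambda_i$, so Lemma \ref{lemlinear} applies at mesh $T_i$. Afterwards the length one part has norm at most $K_*$, and the other parts have norm at most $K_*2^{-bn}$. Passing to the norm $|\cdot|_{T_{i+1},\Lambda_{i+1}}$ multiplies the length $k$ part by at most $K_*^{-k}2^{b(k-1)}$. Hence the new element has norm at most one there.

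Since $T_b=1$, after $b$ steps we have $\|g\cdot A\|\leq\Lambda_b^n$. By \eqref{eqrange}, the range of $g$ is at most $e^{O(b)}\Lambda_bT$. Both $\Lambda_b$ and $e^{O(b)}$ are $T^{o(1)}$.
\end{proof}

\section{Collars}\label{seccollar}

In this section we join two bounded Maurer-Cartan elements by a bounded one. The loss in Proposition \ref{proprefine} can be confined to the top cells of a cylinder. We then cross these cells a few at a time, and magnify each one while it is being crossed.

\begin{lemma}\label{lemmagnify}
Let $R\geq2$ and $S$ be powers of two, and let $Z\subset\R^N$ be a complex of mesh $RS$ and dimension $d\geq1$. Let $\Sigma$ be the $d$-skeleton of $Z\times[0,S]$, viewed as a complex of mesh $S$, and put $\ell'=(3R^{N+1}+2)S$. There is an $O(1)$-Lipschitz map $\chi:Z\times[0,\ell']\rightarrow Z\times[0,S]$ with the following properties.
\begin{enumerate}
\item We have $\chi(z,0)=(z,0)$ and $\chi(z,\ell')=(z,S)$.
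\item The first coordinate of $\chi(z,t)$ lies in every face of the tiling of side $RS$ that contains $z$.
\item The domain is the union of a subpolyhedron which is mapped into $\Sigma$ and finitely many boxes on which $\chi$ is $O(1/R)$-Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $S=1$. Color each unit $d$-cube of $Z$ by the class of its lowest vertex in $(\Z/R)^N$, and number the colors $1,\dots,R^N$. The \emph{center} of such a cube is the concentric cube of side $1/2$. Let $\psi:Z\rightarrow Z$ act on each coordinate by the map which collapses $[j-\frac14,j+\frac14]$ to $j$, for every $j\in\Z$, and is linear in between. It sends the complement of the centers into the $(d-1)$-skeleton.

Define a function $\theta$ on part of $Z\times[0,R^N]$ as follows. It is $0$ at $t=0$ and $1$ at $t=R^N$. Over a center of color $i$ it is $0$ for $t\leq i-1$, is $1$ for $t\geq i$, and is linear in between. Distinct centers are at distance at least $1/4$, so $\theta$ is $4$-Lipschitz. Extend it to a $4$-Lipschitz function $Z\times[0,R^N]\rightarrow[0,1]$ and put $\chi'(z,t)=(\psi(z),\theta(z,t))$. Then $\chi'(z,t)\in\Sigma$ unless $z$ lies in a cube of some color $i$ and $i-1<t<i$.

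For $j\in\{0,\dots,R-1\}$ consider the piecewise linear homeomorphism of $[0,R]$ which has slope $2/R$ on the preimage of $[j,j+1]$ and slope $2(R-1)/R$ elsewhere. Extend it to $\R$ so that it commutes with translation by $R$. A product of such maps gives a $2$-Lipschitz homeomorphism $\varphi_i:Z\rightarrow Z$ which contracts by the factor $2/R$ over each cube of color $i$. It preserves every face of the tiling of side $R$.

We define $\chi$ by concatenation. First move linearly from $(z,0)$ to $(\psi(z),0)$ in unit time. Then, for $i=1,\dots,R^N$ in turn, perform the following three homotopies, each with $\lambda$ running from $0$ to $1$ in time $R$:
$$\chi'\big((1-\lambda)z+\lambda\varphi_i(z),\,i-1\big),\qquad\chi'\big(\varphi_i(z),\,i-1+\lambda\big),\qquad\chi'\big(\lambda z+(1-\lambda)\varphi_i(z),\,i\big).$$
Finally move linearly from $(\psi(z),1)$ to $(z,1)$ in unit time. Since $\varphi_i$ moves points by $O(R)$, the resulting map is $O(1)$-Lipschitz, and it satisfies (1) and (2). It leaves $\Sigma$ only during a middle homotopy, when $\varphi_i(z)$ lies in a cube of color $i$. On these boxes it is $O(1/R)$-Lipschitz.
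\end{proof}

\begin{proposition}\label{propcollar}
For every $K$ there is a function $\ell(s)=s^{1+o(1)}\geq s$, whose values are powers of two, with the following property. Let $s\geq1$, let $Z$ have mesh $\ell=\ell(s)$, let $A$ be a Maurer-Cartan element on $Z$ and let $g\in G(Z)$. Suppose that
$$\|A\|\leq K,\qquad\|g\cdot A\|\leq K,\qquad\rg(g)\leq s.$$
Then there is a $\Gamma\in G(Z\times[0,\ell])$ which restricts to $1$ and $g$ at the two ends, such that $\rg(\Gamma)\leq\ell$ and $\|\Gamma\cdot\pr^*A\|=O(1)$.
\end{proposition}

\begin{proof}
We use induction on $d=\dim Z$. If $d=0$ then $A$ and $g$ are trivial. For $d\geq1$, let $S$ be the value of $\ell(s)$ in dimension $d-1$. The value in dimension $d$ will be chosen at the end, and will be large enough for all the subdivisions that we make.

Apply the induction hypothesis to the $(d-1)$-skeleton of $Z$ at mesh $S$. Together with $1$ on $Z\times0$ and $g$ on $Z\times S$, this gives a gauge $e^\xi$ on the $d$-skeleton $\Sigma$ of $Z\times[0,S]$, with $|\xi|_S\leq1$ and $\|e^\xi\cdot\pr^*A\|=O(1)$. By \eqref{eqderivative} and Lemma \ref{lemforms}(1), we can extend $\xi$ to $Z\times[0,S]$ with $|\xi|_S+|d\xi|_S=O(1)$. Now apply Proposition \ref{proprefine} to $e^\xi\cdot\pr^*A$, relative to $\Sigma$. We obtain a gauge $\Gamma'$ of range at most $s^{1+o(1)}$ which equals $e^\xi$ on $\Sigma$. The element $H=\Gamma'\cdot\pr^*A$ has norm $O(1)$ on $\Sigma$ and at most $R$ everywhere, where $R=s^{o(1)}\geq2$ is a power of two that depends only on $s$ and the constants.

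Let $\chi$ be the map of Lemma \ref{lemmagnify} and put $\bar\chi=\pr\circ\chi$. By property (3), the element
$$\chi^*H=(\chi^*\Gamma')\cdot\bar\chi^*A$$
has norm $O(1)$. By (1) and (2), the linear homotopy from $\pr$ to $\bar\chi$ stays in $Z$ and is constant at both ends of the cylinder. It is $O(1)$-Lipschitz when performed in time $RS$. Corollary \ref{corholonomy} gives $\bar\chi^*A=g'\cdot\pr^*A$, where $g'$ is trivial at the ends and has range $O(RS)$.

Put $\Gamma=(\chi^*\Gamma')g'$. Its range and the numbers $\ell'$ and $RS$ are all bounded by a function $s^{1+o(1)}$. We take $\ell(s)$ to be the next power of two above this bound, and extend $\Gamma$ constantly over $[\ell',\ell]$.
\end{proof}

We use this proposition to change the boundary values of a Maurer-Cartan element on a cube.

\begin{lemma}\label{lempatch}
For every $K$ there are a constant $K'$ and a function $\ell=s^{1+o(1)}$ with the following property. Let $s\geq1$, let $\sigma$ be a $d$-cube whose side $T\geq4\ell$ is a power of two, and let $A$ be a Maurer-Cartan element on $\sigma$ with $|A|_s\leq K$. Let $\gamma\in G(\sigma)$ and $\beta\in G(\partial\sigma)$. Suppose that on $\partial\sigma$ both have range at most $s$, and that $\|\gamma\cdot A\|,\|\beta\cdot A\|\leq K$ there. Then $\beta$ extends to $\gamma'\in G(\sigma)$ with
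$$\|\gamma'\cdot A\|\leq\max\big((1-2\ell/T)^{-d}\|\gamma\cdot A\|,\ K'\big),\qquad\rg(\gamma')\leq C_0\rg(\gamma)+K'\ell.$$
The constant $C_0$ depends only on $\fl$ and $n$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{propcollar} on $\partial\sigma$ to the element $\gamma\cdot A$ and the gauge $\beta\gamma^{-1}$, whose range is at most $2C_{\rg}s$. This gives $\ell\geq s$ and $\Gamma$. On $\sigma^+=\sigma\times0\cup\partial\sigma\times[0,\ell]$, let $\gamma^+$ be equal to $\gamma$ on $\sigma$ and to $\Gamma\pr^*\gamma$ on the collar. Then $\gamma^+\cdot\pr^*A$ has norm $O(1)$ on the collar, and $\gamma^+=\beta$ on $\partial\sigma\times\ell$.

Let $j:\sigma\rightarrow\sigma^+$ map the concentric cube of side $T-2\ell$ onto $\sigma$ by a homothety, and map the remaining radial segment ending at $x\in\partial\sigma$ linearly onto $x\times[0,\ell]$. Its Lipschitz constant is bounded in terms of $d$. The map $\pr\circ j$ fixes $\partial\sigma$ and moves points by $O(\ell)$. Since $|A|_\ell\leq K$, Corollary \ref{corholonomy} gives $j^*\pr^*A=g'\cdot A$, where $g'$ is trivial on $\partial\sigma$ and has range $O(\ell)$. Put $\gamma'=(j^*\gamma^+)g'$. The first estimate follows from $\gamma'\cdot A=j^*(\gamma^+\cdot\pr^*A)$, and the second from \eqref{eqrange}.
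\end{proof}

The constant $K'$ does not depend on the size of $\gamma\cdot A$ in the interior of $\sigma$. This is what allows us to use the lemma at arbitrarily many scales.

\section{Correcting approximate Maurer-Cartan elements}\label{seccorrect}

The goal of this section is to prove a relative version of Theorem \ref{thmapprox}.

\begin{definition}
Let $X$ have mesh $T$. An element $B\in\g^1(X)$ is a \emph{$K$-approximate solution} if $\|B\|\leq K$ and $|\F(B)|_S\leq K/S$ for all $1\leq S\leq T$.
\end{definition}

Since $|\F(B)|_S=\max_kS^{2-k}\|\F(B)_k\|$, the first condition of Theorem \ref{thmapprox} implies that $B$ is a $K$-approximate solution. The property is preserved by restriction and by subdivision.

\begin{theorem}\label{thmcorrect}
For all $K\geq1$ and $0<\varepsilon\leq1$ there are $K',\varepsilon'>0$ with the following property. Let $B$ be a $K$-approximate solution on a complex $X\subset\R^N$ of mesh $T$, and let $A$ be a Maurer-Cartan element with $|A-B|_T\leq KT^{-\varepsilon}$. Then there is a $g\in G(X)$ with
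$$\|g\cdot A\|\leq K'\qquad\text{and}\qquad\rg(g)\leq K'T^{1-\varepsilon'}.$$
\end{theorem}

\begin{proof}
We use induction on $d=\dim X$, the case $d=0$ being trivial. Within dimension $d$ we use a second induction on the scale.

\emph{Choice of constants.} Put $C_1=C_0C_{\rg}$ and fix a power of two $p\geq2$ with $\sqrt p\geq2C_1$. Let $\sigma$ be a $d$-cube of the subdivision of $X$ of mesh $S\leq T$. By Lemma \ref{lemstable} there is a Maurer-Cartan element $A^\sigma$ on $\sigma$ with $|A^\sigma-B|_S=O(1/S)$. Choose $K_0\geq K$ such that
\begin{equation}\label{eqlocal}
|A^\sigma-B|_{S/p}\leq K_0(S/p)^{-\varepsilon}
\end{equation}
whenever $S\geq p$. Let $K_1$ and $\varepsilon_1$ be the constants that the theorem provides in dimension $d-1$ for $K_0$ and $\varepsilon$. We may assume that $\varepsilon_1\leq\varepsilon/n$, and we put $\varepsilon'=\varepsilon_1/2$.

A \emph{problem at scale $S$} is a subcomplex $Z\subseteq X$ of mesh $S$, together with a Maurer-Cartan element $A'$ on $Z$ such that $|A'-B|_S\leq K_0S^{-\varepsilon}$. A \emph{solution of size $(a,r)$} is a $g\in G(Z)$ with $\|g\cdot A'\|\leq a$ and $\rg(g)\leq r$, which in addition satisfies
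\begin{equation}\label{eqskeleton}
\|g\cdot A'\|\leq K_1\quad\text{and}\quad\rg(g)\leq K_1S^{1-\varepsilon_1}\qquad\text{on }Z^{(d-1)}.
\end{equation}
By the induction on $d$, every problem has a gauge $\beta$ on $Z^{(d-1)}$ that satisfies \eqref{eqskeleton}. We will extend it to a solution whose size $(a(S),r(S))$ depends only on $S$ and the constants.

\emph{Small scales.} Let $S_0\geq p$ be a constant, to be specified below. For $S\leq S_0$, extend $\log\beta$ by Lemma \ref{lemforms}(1). By \eqref{eqderivative}, the size of this solution is bounded in terms of $S_0$ and the earlier constants.

\emph{From $S/p$ to $S$.} Let $S>S_0$, let $(Z,A')$ be a problem at scale $S$ and let $\sigma$ be a $d$-cube of $Z$. By \eqref{eqlocal}, the pair $(\sigma,A^\sigma)$ is a problem at scale $S/p$. Let $\gamma^\sigma$ be a solution of size $(a(S/p),r(S/p))$. Since $|A^\sigma-A'|_S=O(S^{-\varepsilon})$, Lemma \ref{lemcompare} gives $A^\sigma=g^\sigma\cdot A'$ on $\sigma$ with $|\log g^\sigma|_S=O(S^{-\varepsilon})$. In particular $\rg(g^\sigma)=O(S^{1-\varepsilon/n})$. Put $\gamma=\gamma^\sigma g^\sigma$, so that $\gamma\cdot A'=\gamma^\sigma\cdot A^\sigma$.

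We check the hypotheses of Lemma \ref{lempatch}, with $s$ a sufficiently large constant multiple of $S^{1-\varepsilon_1}$. The boundary $\partial\sigma$ lies in the $(d-1)$-skeleton at both scales. So by \eqref{eqskeleton}, on $\partial\sigma$ the gauges $\gamma$ and $\beta$ have range at most $s$, and $\gamma\cdot A'$ and $\beta\cdot A'$ have norm at most $K_1$. Furthermore
$$\|A'_k\|\leq K+K_0S^{k-1-\varepsilon}\leq K+K_0s^{k-1},$$
so that $|A'|_s\leq K+K_0$. None of these bounds involves $a(S/p)$, $r(S/p)$ or $S_0$.

The width of the collar in Lemma \ref{lempatch} is $\ell=S^{1-\varepsilon_1+o(1)}$. If $S_0$ is large enough, the lemma therefore applies on every $\sigma$. It extends $\beta$ to a solution of size
$$a(S)=\max\big((1+S^{-\varepsilon'})\,a(S/p),\ K_2\big),\qquad r(S)=C_1\,r(S/p)+S^{1-\varepsilon'},$$
where $K_2\geq K_1$ is a constant.

\emph{Conclusion.} The product of the factors $1+S^{-\varepsilon'}$ over all powers of two converges, so $a(S)$ is bounded. Since $\varepsilon'\leq1/2$ we have $C_1\leq\frac12p^{1-\varepsilon'}$, and hence $r(S)=O(S^{1-\varepsilon'})$. The pair $(X,A)$ is a problem at scale $T$, which proves the theorem.
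\end{proof}

\begin{corollary}\label{correlative}
Let $(X,X_0)$ have mesh $T$ and let $f:X\rightarrow Y$ be a Lipschitz map which is $K$-Lipschitz on $X_0$. Suppose that $f^*\omega$ is gauge equivalent relative to $X_0$ to an element $A$ with $|A-B|_T\leq KT^{-\varepsilon}$, where $B$ is a $K$-approximate solution. Put $X^+=X\times0\cup X_0\times[0,T]$. Then $f\circ\pr:X^+\rightarrow Y$ is homotopic relative to $X_0\times T$ to an $O(1)$-Lipschitz map.
\end{corollary}

\begin{proof}
If $T$ is bounded by a constant then $\|A\|=O(1)$, and Corollary \ref{corshadow} applies directly. Otherwise let $g$ be given by Theorem \ref{thmcorrect}. On $X_0$ both $A=f^*\omega$ and $g\cdot A$ have norm $O(1)$. Apply Proposition \ref{propcollar} there to $g\cdot A$ and $g^{-1}$; for large $T$ we have $\ell\leq T$. As in Lemma \ref{lempatch}, this extends $g$ to a gauge $g^+$ on $X^+$ which is trivial on $X_0\times[\ell,T]$ and satisfies $\|g^+\cdot\pr^*A\|=O(1)$. Now apply Corollary \ref{corshadow}.
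\end{proof}

Theorem \ref{thmapprox} is the case $X_0=\emptyset$.

\section{Approximate scaling of a gauge orbit}

To apply Corollary \ref{correlative}, we need a path in a given gauge orbit that stays close to $t\mapsto\delta_tA$. By Proposition \ref{propfactor} this is a finite-dimensional problem.

We use two facts about a continuous semialgebraic function on a compact semialgebraic set. First, the set has a semialgebraic triangulation in which the function is affine on each simplex and a given semialgebraic subset is a union of open simplices (Theorem 4.5 of \cite{Cos}). Second, the function is H\"older continuous, by the \L ojasiewicz inequality (Section 2.6 of \cite{BCR}).

\begin{lemma}\label{lemsemialg}
Let $\delta_t$ act on $V=\R^b$ with positive integer weights $w_1,\dots,w_b$, and give $V$ the maximum norm. Let $E$ be a finite-dimensional vector space, let $\Phi:E\rightarrow V$ be a fixed polynomial map, and put $\rho(\xi)=\max(1,\max_i|\Phi_i(\xi)|^{1/w_i})$. There is an $\varepsilon>0$ such that for every $L\geq1$ there is a continuous map $c:\{\rho\leq L\}\times[0,1]\rightarrow E$ with $c(\xi,1)=\xi$, $c(\xi,0)=0$ and
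$$\big|\delta_L^{-1}\big(\Phi(c(\xi,t))-\delta_t\Phi(\xi)\big)\big|=O(L^{-\varepsilon}).$$
\end{lemma}

\begin{proof}
Put $v(\xi)=\delta_{\rho(\xi)}^{-1}\Phi(\xi)$ and $\mu(\xi)=1/\rho(\xi)$. Embed $E$ in a Euclidean space by the bounded semialgebraic map
$$\xi\mapsto\big(\xi/(1+|\xi|),\ v(\xi),\ \mu(\xi)\big),$$
and let $\bar E$ be the closure of its image. The functions $v$ and $\mu$ extend continuously to $\bar E$. Triangulate $\bar E$ so that $\mu$ is affine on simplices and $E$ is a union of open simplices. In the metric of this triangulation, $v$ is H\"older continuous with some exponent $0<\varepsilon\leq1$.

Let $a$ be the least positive value of $\mu$ at a vertex. A point $\xi\in E$ with $\mu(\xi)<a$ can be written uniquely as $(1-\lambda)x_0+\lambda x_1$ with $0<\lambda<1$. Here $x_0$ lies in the face of its simplex spanned by the vertices with $\mu=0$, and $x_1$ lies in the opposite face. For $0<y<a$, let $\xi[y]$ be the point obtained by replacing $\lambda$ by $y/\mu(x_1)$. It lies in the same open simplex, hence in $E$, and it depends continuously on $(\xi,y)$. We have $\mu(\xi[y])=y$. If $y\geq\mu(\xi)$, its distance from $\xi$ is $O(y)$, so that
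\begin{equation}\label{eqholder}
|v(\xi[y])-v(\xi)|=O(y^\varepsilon).
\end{equation}

Fix $L_0>\max(1/a,\rho(0))$. Define $c'(\xi,t)=\xi$ if $\rho(\xi)\leq L_0$, and
$$c'(\xi,t)=\xi\big[1/\max(t\rho(\xi),L_0)\big]$$
otherwise. This is continuous on $E\times[0,1]$. The map $c'_0=c'(-,0)$ takes values in $\{\rho\leq L_0\}$ and fixes $0$. For $\rho(\xi)\leq L$ we put $c(\xi,t)=c'(\xi,t)$ if $t\geq1/L$, and $c(\xi,t)=c'_0(Lt\xi)$ if $t\leq1/L$. The two formulas agree at $t=1/L$.

Write $\rho=\rho(\xi)$. If $t\rho\leq L_0$, then $\Phi(c(\xi,t))$ and $\delta_t\Phi(\xi)$ are both bounded, and the error is $O(1/L)$. If $t\rho>L_0$, then by \eqref{eqholder} the error is
$$\big|\delta_{t\rho/L}\big(v(c(\xi,t))-v(\xi)\big)\big|\leq\frac{t\rho}{L}\,O\big((t\rho)^{-\varepsilon}\big)=O(L^{-\varepsilon}),$$
because $t\rho\leq L$.
\end{proof}

\begin{proposition}\label{propcontract}
Fix $X$ and $A^0$ as in Section \ref{sechopf}, and put $G_L=\{\gamma\in G(X):\|\gamma\cdot A^0\|_{(L)}\leq K\}$. There is an $\varepsilon>0$ such that for every $L\geq1$ there is a continuous map $\Theta:G_L\times[0,1]\rightarrow G(X)$ with $\Theta(\gamma,1)=\gamma$, $\Theta(\gamma,0)=1$ and
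$$\|\Theta(\gamma,t)\cdot A^0-\delta_t(\gamma\cdot A^0)\|_{(L)}=O(L^{-\varepsilon}).$$
\end{proposition}

\begin{proof}
Write $\gamma=g\,e^\xi e^\tau$ as in Proposition \ref{propfactor}. The polynomial map $\Phi(\xi)=e^\xi\cdot A^0$ sends $E$ into a finite-dimensional space $V$ spanned by elements of homogeneous weight. For $\gamma\in G_L$ we have $\rho(\xi)=O(L)$. Apply Lemma \ref{lemsemialg} with a constant multiple of $L$, put $\zeta=\delta_t\log g$, and define
$$\Theta(\gamma,t)=e^\zeta\,e^{c(\xi,t)}\,e^{t\tau}.$$
The last factor fixes $A^0$, so $\Theta(\gamma,t)\cdot A^0=e^\zeta\cdot\Phi(c(\xi,t))$. By \eqref{eqscaling}, we have $\delta_t(\gamma\cdot A^0)=e^\zeta\cdot'\delta_t\Phi(\xi)$, where $\cdot'$ is the action for $\partial^{(t)}$. Now $\|\zeta\|_{(L)}=O(1)$. The map $\partial-\partial^{(t)}$ strictly raises the weight, so $\|(\partial-\partial^{(t)})\zeta\|_{(L)}=O(1/L)$. The estimate follows from \eqref{eqtwo} and Lemma \ref{lemsemialg}.
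\end{proof}

\section{Application: The Lipschitz filtration of a mapping space}

We can now prove the main theorem. Fix $X$ of mesh $1$ and a Lipschitz map $f_0\in\M$, and put $A^0=f_0^*\omega$. We identify $D^m$ with the cube $D=[0,1]^m$, with coordinates $u$. In this section constants may depend on $X$, $Y$, $f_0$ and $m$, but not on $L$ or on the family.

\begin{proof}[Proof of Theorem \ref{thmmain}]
We may assume that $L$ is a power of two. Let $F:X\times D\rightarrow Y$ be the given family, with values in the interior of $Y$ as in Convention \ref{convspaces}.

\emph{Smoothing in the parameter.} Choose a fine finite smooth partition of unity $\{\phi_i\}$ on $D$ and points $u_i$ in the support of $\phi_i$. If this support meets $\partial D$, choose $u_i\in\partial D$ and put $f^i=F_{u_i}$. Otherwise let $f^i$ be a Lipschitz map uniformly close to $F_{u_i}$. The linear homotopy from $F$ to $\sum_i\phi_i(u)f^i(x)$ stays in $Y$, and over $\partial D$ it consists of $L$-Lipschitz maps. This part of the homotopy can be reinserted in a collar of $\partial D$, so it suffices to treat the new family. We may thus assume that $u\mapsto F_u$ is smooth in the Lipschitz norm, and that $F_u$ is $L$-Lipschitz for all $u$ in an open neighborhood $U$ of $\partial D$.

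\emph{Lifting to the gauge group.} The coefficients of $F^*\omega$ now lie in the algebra of smooth forms on $D$ with values in the Banach algebra $\Omega^*(X)$. In this algebra, radial integration in $D$ contracts the ideal of forms that vanish on $X\times0$. The first part of Lemma \ref{lemcompare} therefore shows that $F^*\omega$ is gauge equivalent in this algebra to $\pr^*F_0^*\omega$. Since $F_0^*\omega$ is gauge equivalent to $A^0$, restriction to the slices gives a continuous map $u\mapsto\gamma_u\in G(X)$ with
$$\gamma_u\cdot A^0=F_u^*\omega.$$
For a suitable constant $K$ we have $\gamma_u\in G_L$ for all $u\in U$.

\emph{The exact and the approximate solution.} Choose a smooth function $t:D\rightarrow[0,1]$ which is supported in $U$ and equals $1$ on $\partial D$. Put $\gamma'_u=\Theta(\gamma_u,t(u))$ for $u\in U$, and $\gamma'_u=1$ elsewhere. Then $u\mapsto\gamma'_u\gamma_u^{-1}$ is continuous and trivial on $\partial D$. Approximate it uniformly by a smooth map $\kappa:D\rightarrow G(X)$ which is trivial on $\partial D$. We view $\kappa$ as a gauge on $X\times D$ and put
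$$A=\kappa\cdot F^*\omega,\qquad B=\delta_{t(u)}F^*\omega.$$
Proposition \ref{propcontract} applies on $U$, and outside $U$ we have $B=0$ and $\|A^0\|_{(L)}=O(1/L)$. So for a close enough approximation,
\begin{equation}\label{eqslices}
\|(A-B)|_{X\times u}\|_{(L)}=O(L^{-\varepsilon})\qquad\text{for all }u\in D.
\end{equation}
By \eqref{eqscaling}, the curvature of $B$ is
\begin{equation}\label{eqcurvature}
\F(B)=(\partial-\partial^{(t)})B+dt\wedge\dot\delta_tF^*\omega,
\end{equation}
where $\dot\delta_t$ is the derivative of $\delta_t$ with respect to $t$. The first term lies in lengths at least three.

\emph{Stretching.} Transport everything to $\mathbf X=LX\times[0,M]^m$, where $M$ is a multiple of $L$. This is a complex of mesh $L$. Let $\mathbf X_0=LX\times\partial[0,M]^m$. As $M\rightarrow\infty$ with all other data fixed, every term that contains a differential $du_i$ tends to zero uniformly. We can therefore choose $M$, depending on $F$, $\kappa$ and $L$, such that the following hold.
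\begin{enumerate}
\item The map $F$ is $O(1)$-Lipschitz on the part of $\mathbf X$ that lies over $U$, and in particular on $\mathbf X_0$. Hence $\|B\|=O(1)$.
\item The last term of \eqref{eqcurvature} has norm at most $L^{-2}$. Hence $|\F(B)|_S=O(1/S)$ for $1\leq S\leq L$.
\item We have $|A-B|_L=O(L^{-\varepsilon})$, by \eqref{eqslices}.
\end{enumerate}
These are the hypotheses of Corollary \ref{correlative}, and its constant does not depend on $M$. The complex $\mathbf X^+$ is the product of $LX$ with the disc obtained by attaching a collar to $[0,M]^m$. We conclude that the family is homotopic, relative to the boundary of this disc, to a map whose slices are $O(1)$-Lipschitz on $LX$. On $X$ these slices are $O(L)$-Lipschitz.
\end{proof}

Theorem \ref{thmnull} is the case $m=1$, applied to a nullhomotopy and with $L+1$ in place of $L$. It also holds for targets with finite fundamental group, because a nullhomotopy lifts to the compact universal cover.

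\begin{proof}[Proof of Corollary \ref{corbars}]
A cycle of degree $j$ in $\M_L$ and a chain bounding it in $\M$ are carried by a map $(P,P_0)\rightarrow(\M,\M_L)$ from a finite CW pair of dimension at most $j+1$. Apply Theorem \ref{thmmain} to the cells outside $P_0$, one dimension at a time, using the homotopy extension property. The vertices outside $P_0$ are first moved to $f_0$. Each dimension multiplies the Lipschitz bound by a constant. Hence the map is homotopic relative to $P_0$ to a map into $\M_{CL}$, and the cycle bounds there.
\end{proof}

\end{document}
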